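\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The scattering map and growth of Sobolev norms]{The scattering map and growth of Sobolev norms for the cubic Schr\"odinger equation in a harmonic trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

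\begin{document}

\begin{abstract}
Let $H=\Delta+|x|^2$ be the harmonic oscillator on $\R^2$, where $\Delta$ is the positive Laplacian. We consider the cubic equation $i\partial_tu=Hu\pm|u|^2u$. For every $s>1$ and $M\ge2$ we construct a radial Schwartz solution whose Sobolev norm of order $s$ grows from $1/M$ to $M$ in time at most $M^{c(s)}$. With the modified wave operators of Hani and Thomann, our construction also yields solutions with unbounded Sobolev norm for the cubic equation on $\R^3$ trapped in two directions. The flow in the trap is an iteration of the scattering map. We analyze it in the phase space introduced for that map by Hassell and Jia, in which a fast particle is described by its energy and its time of passage through the perturbation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{The scattering map and the time of passage}
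We study the Gross--Pitaevskii equation
\begin{equation}\label{eq:GP}
i\partial_tu=Hu+\iota|u|^2u,\qquad H=\Delta+|x|^2,\qquad x\in\R^2,\quad\iota\in\{1,-1\},
\end{equation}
where $\Delta=-\partial_{x_1}^2-\partial_{x_2}^2$. All our solutions have small mass, so they are global for either sign. We write $\|\cdot\|$ for the $L^2$ norm and set
\[
\|f\|_{\Sigma^s}=\|f\|+\|\Delta^{s/2}f\|+\||x|^sf\|.
\]
This is equivalent to the norm $\|H^{s/2}f\|$, which the linear flow preserves. Conservation of mass and energy controls the $\Sigma^1$ norm of a solution of \eqref{eq:GP}. Our question is whether the nonlinearity can make a norm with $s>1$ large when it is initially small. This is the trapped version of Bourgain's problem on the transfer of energy to high frequencies.

The link with scattering theory is the lens transform. It identifies a time interval of length $\pi/2$ for \eqref{eq:GP} with the whole time axis for the cubic equation without a trap. The values of $u$ at the two ends of the interval become the asymptotic data at $t=\mp\infty$. For radial solutions the map
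\begin{equation}\label{eq:S def}
S:u(0)\longmapsto-u(\pi/2)
\end{equation}
is therefore the nonlinear scattering map, up to a normalizing constant (see Appendix~\ref{app:lens}). We have $u(k\pi/2)=(-1)^kS^k(u(0))$, so our question concerns the iterates of $S$.

Hassell and Jia \cite{HJ} identified the phase space of the scattering map for linear Schr\"odinger operators whose perturbation is compactly supported in spacetime. A particle of large momentum $Z$ crosses the perturbation at essentially one instant $t_0$. Its trajectory is labelled by $Z$, by $t_0$ and by its impact parameter. The last two are the fibre coordinates of the 1-cusp cotangent bundle, and $t_0$ is conjugate to the energy $|Z|^2$. For radial waves the impact parameter vanishes and only the pair $(t_0,|Z|^2)$ remains. In the trap $t_0$ becomes an angle $\theta=-4t_0$, and the energy takes the values $4n+2$.

This picture suggests a mechanism, which we first describe informally. In one passage through a potential, a particle acquires a phase proportional to $n^{-1/2}I(\theta)$, where $I(\theta)$ is the integral along its path of the potential frozen at the time of passage. Under repeated passages it follows the Hamilton flow of this symbol. Thus $\theta$ drifts, at a rate proportional to $n^{-3/2}$, while $n^{-1/2}I(\theta)$ stays constant. If $I$ varies strongly with $\theta$, the energy must change by a large factor.

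We let the solution supply its own potential. Most of its mass lies in a Gaussian cloud whose width oscillates between $\kappa^{-1}$ and $\kappa$ with the period of the trap. For this cloud $\max I/\min I=\kappa^2$. We add a fast wave packet of tiny mass, timed to cross the cloud when the cloud is widest. The time of passage drifts until the packet crosses the cloud when it is narrowest, and by then the energy of the packet has been multiplied by $\kappa^4$. This is a form of Fermi acceleration. Since $S$ commutes with dilations, we can do the analysis in a frame where the cloud is at rest and the packet simply moves from $\theta=\pi$ to $\theta=0$.

There are two difficulties. The packet must be heavy enough to dominate the $\Sigma^s$ norm, and for $s$ close to $1$ the resulting recoil of the cloud changes the phase of the packet by a large amount. So we cannot linearize about a fixed cloud. Also, the drift is so slow that Gronwall's inequality is of no use. We therefore do not approximate the solution. We control it by conservation laws, and we test it against a WKB state in $\theta$ built from the actual motion of the cloud. This state is not concentrated in the time of passage, which makes its interaction with any three other waves small.

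\subsection{Main results}
Our main theorem gives growth from arbitrarily small to arbitrarily large norm, in polynomial time and for every $s>1$.

\begin{thm}\label{thm:main}
Let $s>1$ and $\iota\in\{1,-1\}$. There is $c=c(s)$ such that, for every $M\ge2$, equation \eqref{eq:GP} has a global radial Schwartz solution $u$ with
\[
\|u(0)\|_{\Sigma^s}\le M^{-1},\qquad\|\Delta^{s/2}u(T)\|\ge M\quad\text{for some }0<T\le M^c.
\]
\end{thm}

\begin{remark}
The conclusion is false for $s=1$, by the conservation laws. The theorem shows that an upper bound for $\|u(t)\|_{\Sigma^s}$ which is uniform on a ball of initial data must grow at least like a power of $t$. We have not tried to optimize $c(s)$.
\end{remark}

Two corollaries are proved in Section~\ref{subsec:corollaries}. The first concerns the continuous resonant equation of Faou, Germain and Hani \cite{FGH}. Up to a constant factor in time it can be written \cite{GHT} as
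\begin{equation}\label{eq:CR}
i\partial_tg=\cT(g),\qquad\cT(g)=2\int_0^{\pi/2}e^{itH}\big(|e^{-itH}g|^2e^{-itH}g\big)\,dt.
\end{equation}

\begin{coro}\label{coro:CR}
Let $s>1$. For every $M\ge2$, equation \eqref{eq:CR} has a radial Schwartz solution with real initial data such that $\|g(0)\|_{\Sigma^s}\le M^{-1}$ and $\|g(T)\|_{\Sigma^s}\ge M$ for some $0<T\le M^{c(s)}$.
\end{coro}

The second gives an infinite cascade in a cigar-shaped trap. Let $\tilde H=H-\partial_{x_3}^2$ on $\R^3$, and let $\Sigma^s(\R^3)$ have the norm $\|\tilde H^{s/2}U\|$.

\begin{coro}\label{coro:cigar}
Let $\iota\in\{1,-1\}$, and let $s$ be a sufficiently large integer. There are $\delta>0$ and a solution $U\in C([0,\infty);\Sigma^s(\R^3))$ of
\begin{equation}\label{eq:cigar}
i\partial_tU=\tilde HU+\iota|U|^2U
\end{equation}
such that $\limsup_{t\to\infty}(\log t)^{-\delta}\|U(t)\|_{\Sigma^s(\R^3)}=\infty$.
\end{coro}

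\begin{remark}
The solution in Theorem~\ref{thm:main} depends on $M$. We do not decide whether a single solution of the fully trapped equation \eqref{eq:GP} can be unbounded in $\Sigma^s$.
\end{remark}

\subsection{Relation with previous literature}
The growth of Sobolev norms for Hamiltonian equations was put forward as a problem by Bourgain \cite{B96,B00}. For the cubic equation on $\TT^2$, growth from small to large norm is the theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Guardia and Kaloshin \cite{GK} obtained growth by an arbitrary factor in polynomial time. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} found unbounded solutions on $\R\times\TT^d$, $2\le d\le4$. See \cite{CGIS} for recent work on quasilinear equations. Theorem~\ref{thm:main} and Corollary~\ref{coro:cigar} are the counterparts of these results for a harmonic trap. The construction in \cite{CKSTT} uses finite sets of Fourier modes that are closed under resonant interactions, and our mechanism is different.

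For \eqref{eq:GP} itself, Planchon, Tzvetkov and Visciglia \cite{PTV} proved the upper bound $t^{2(s-1)/3+\varepsilon}$ in the defocusing case, for even integers $s$. The lower bounds known to us all concern other equations. Linear oscillators with time-dependent perturbations are treated by Delort \cite{Delort}, Maspero \cite{Maspero}, Faou and Rapha\"el \cite{FR}, and Liang and Zhao \cite{LZ}. Chabert \cite{Chabert} adds to \eqref{eq:GP} an external potential that decays in time. Schwinte and Thomann \cite{ST} obtain growth for a coupled system of lowest Landau level equations. Hani and Thomann \cite{HT} reduced the small data asymptotics of \eqref{eq:cigar} to \eqref{eq:CR}. To our knowledge, growth by an arbitrarily large factor was not known for any of \eqref{eq:GP}, \eqref{eq:CR} and \eqref{eq:cigar}.

Our use of the time of passage as a phase space coordinate comes from \cite{HJ}, which builds on the scattering theory of Gell-Redman, Gomes and Hassell \cite{GGH}. Jia \cite{Jia} has used that framework to recover potentials from the scattering map. We do not apply the Fourier integral operator theorem of \cite{HJ}, since our potential is not compactly supported and must be followed through many passages. Instead we work in an exact model of the radial part of its phase space.

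Several other ingredients are borrowed. The lens transform goes back to Niederer \cite{Nie}; see also \cite{Carles,Tao}. The oscillating cloud is the breathing mode of Pitaevskii and Rosch \cite{PR}, and such Gaussians also underlie \cite{FR,Chabert}. Our final dilation plays the role of the frequency scaling in \cite{CKSTT}. The matrices in Lemma~\ref{lem:spectrum} were studied by Gon\c{c}alves \cite{Gon} and by Gon\c{c}alves and Zagier \cite{GZ} in connection with sharp Strichartz inequalities, and we claim no novelty for their eigenvalues. We use modulation as in Weinstein \cite{Wei} and a normal form as in Shatah \cite{Sha}. The deduction of an infinite cascade from a modified wave operator follows \cite{HPTV}.

\subsection{Outline of this article}
In Section~\ref{sec:rep} we represent radial functions on the circle of passage times and expand $S$ for small data. Section~\ref{sec:packets} introduces wave packets on this circle and proves the two estimates for them that we need. In Section~\ref{sec:drift} we prove that the time of passage drifts as predicted. The main theorem and its corollaries follow in Section~\ref{sec:growth}. The appendices contain two explicit computations.

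\section{The scattering map on the circle of passage times}\label{sec:rep}

\subsection{Radial functions and the Hardy space}
Let $L_n$ be the Laguerre polynomials and $\ell_n(y)=e^{-y/2}L_n(y)$. The functions $e_n(x)=\pi^{-1/2}\ell_n(|x|^2)$, $n\ge0$, form an orthonormal basis of the radial functions in $L^2(\R^2)$, and $He_n=(4n+2)e_n$. We identify $f=\sum f_ne_n$ with the function
\[
f(\theta)=\sum_{n\ge0}f_nz^n,\qquad z=e^{i\theta},
\]
in the Hardy space $\cH\subset L^2(\TT,d\theta/2\pi)$. Let $\Pi$ be the orthogonal projection onto $\cH$. Inner products are linear in the first argument. Since
\[
(e^{-itH}f)(0)=\pi^{-1/2}e^{-2it}f(\theta)\big|_{\theta=-4t},
\]
the value $f(\theta)$ is the amplitude for passing through the origin at time $-\theta/4$.

Define $K_0e_n=ne_n$, $K_+e_n=(n+1)e_{n+1}$ and $K_-e_n=ne_{n-1}$. With $D_\theta=-i\partial_\theta$ these are the operators $D_\theta$, $e^{i\theta}(D_\theta+1)$ and $e^{-i\theta}D_\theta$ on the circle, all of which commute with $\Pi$. The Laguerre recurrences take the form
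\begin{equation}\label{eq:Laguerre}
(n+1)\ell_{n+1}=\big(n+1-\tfrac y2+y\partial_y\big)\ell_n,\qquad n\ell_{n-1}=\big(n-\tfrac y2-y\partial_y\big)\ell_n.
\end{equation}
Subtracting them gives $K_+-K_-=1+x\cdot\nabla$. Adding them, and using $H=4K_0+2$, gives
\begin{equation}\label{eq:Delta}
|x|^2=2(1-\cos\theta)D_\theta+1-e^{i\theta},\qquad\Delta=2(1+\cos\theta)D_\theta+1+e^{i\theta}.
\end{equation}
So a state of high energy has mostly potential energy near $\theta=\pi$, and mostly kinetic energy near $\theta=0$.

For $p\in\mathbb C$ with $|p|<1$, let
\[
(\pi_pf)(z)=\frac{\sqrt{1-|p|^2}}{1-\bar pz}\,f\Big(\frac{z-p}{1-\bar pz}\Big).
\]
This operator is unitary on $L^2(\TT)$, commutes with $\Pi$, and has inverse $\pi_{-p}$. If $p=e^{i\vartheta}\tanh\varsigma$, then $\pi_p=\exp\varsigma(e^{-i\vartheta}K_+-e^{i\vartheta}K_-)$. In particular, the dilation $(D_\kappa f)(x)=\kappa f(\kappa x)$ equals $\pi_p$ with $p=\tanh\log\kappa$. For $|p|\le1/2$ we shall use two facts.
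\begin{itemize}
\item On the circle, $\pi_pf=j_p\cdot(f\circ\varphi_p)$, where $j_p=1+O(|p|)$ and $\varphi_p(\theta)=\theta+O(|p|)$ in every $C^k$ norm.
\item Along a $C^1$ path $p(t)$, the operator $\pi_p^{-1}\frac d{dt}\pi_p$ is a linear combination of $1,K_0,K_+,K_-$ with coefficients $O(|\dot p|)$.
\end{itemize}

\subsection{The resonant form}
Put $U_f(\theta,y)=\sum f_ne^{in\theta}\ell_n(y)$, so that $e^{-itH}f=\pi^{-1/2}e^{-2it}U_f(-4t,|x|^2)$. Define, at first for finite sums,
\begin{equation}\label{eq:Q}
\cQ(f_1,f_2,f_3,f_4)=\frac1{2\pi}\int_\TT\int_0^\infty U_{f_1}U_{f_2}\overline{U_{f_3}U_{f_4}}\,dy\,d\theta=\la\cT(f_1,f_2,f_3),f_4\ra.
\end{equation}
Then $\cT(f,f,f)$ is the map $\cT(f)$ of \eqref{eq:CR}. Note that $\cQ(e_{n_1},e_{n_2},e_{n_3},e_{n_4})=0$ unless $n_1+n_2=n_3+n_4$.

Let $V_k\subset\cH\otimes\cH$ be the span of the vectors $e_n\otimes e_{k-n}$, $0\le n\le k$. We regard its elements as sequences $G(0),\dots,G(k)$. There is a self-adjoint operator $\sQ$ on each $V_k$ such that $\cQ(f_1,f_2,f_3,f_4)=\la\sQ(f_1\otimes f_2),f_3\otimes f_4\ra$. Define a nonnegative operator $\sC$ on $V_k$ by
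\begin{equation}\label{eq:Casimir}
\la\sC G,G\ra=\sum_{n=0}^{k-1}(n+1)(k-n)\,|G(n+1)-G(n)|^2.
\end{equation}
Let $\bK_\pm=K_\pm\otimes1+1\otimes K_\pm$, and let
\begin{equation}\label{eq:omega}
\omega_n=4^{-n}\binom{2n}n=\big(\pi(n+\tfrac14)\big)^{-1/2}+O(n^{-5/2}).
\end{equation}
This sequence is decreasing, with $\omega_0=1$, $\omega_1=1/2$ and $\omega_2=3/8$.

\begin{lmm}\label{lem:spectrum}
The operator $\sQ$ commutes with $\bK_\pm$. The space $V_k$ has an orthogonal basis, indexed by $0\le j\le k$, on which $\sC=j(j+1)$ and $\sQ=q_j$. Here $q_j=\frac12\omega_{j/2}^2$ for even $j$, and $q_j=0$ for odd $j$. In particular,
\[
0\le\sQ\le\tfrac12,\qquad\sQ\le C(1+\sC)^{-1/2},
\]
with $C$ independent of $k$.
\end{lmm}

\begin{proof}
See Appendix~\ref{app:spectrum}.
\end{proof}

It follows that $\cQ$ and $\cT$ are bounded on $\cH$. Differentiating along the one-parameter groups above, we also find that
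\begin{equation}\label{eq:invariance}
\cQ(\pi_pf_1,\pi_pf_2,\pi_pf_3,\pi_pf_4)=\cQ(f_1,f_2,f_3,f_4).
\end{equation}

The generating function of the Laguerre polynomials gives $\sum z^nw^m\int e^{-2y}L_nL_m\,dy=(2-z-w)^{-1}$, so $\cQ(e_0,e_n,e_0,e_n)=\omega_n/2$. Define
\[
\Lambda e_n=\omega_ne_n,\qquad\Lambda_p=\pi_p\Lambda\pi_p^{-1}.
\]
Then $\cT(e_0)=\frac12e_0$ and $2\cT(e_0,w,e_0)=\Lambda w$, while $\cT(e_0,e_0,w)=0$ if $w\perp e_0$. Hence, if $\psi=a\pi_pe_0$ with $a\in\mathbb C$ and $r\perp\pi_pe_0$,
\begin{equation}\label{eq:T expand}
\cT(\psi+r)=\tfrac12|a|^2\psi+|a|^2\Lambda_pr+2\cT(\psi,r,r)+\cT(r,r,\psi)+\cT(r).
\end{equation}
Thus $\Lambda_p$ describes the scattering of a small wave by the Gaussian $\pi_pe_0$. The decay $\omega_n\sim n^{-1/2}$ is that of the symbol discussed in the introduction.

\subsection{The scattering map for small data}
We use the standard Cauchy theory for \eqref{eq:GP}; see \cite[Section~9.2]{Caz} and \cite{Carles11}. The Strichartz estimates for $e^{-itH}$ hold on bounded time intervals. Schwartz data of small mass give unique global Schwartz solutions, which conserve $\|u\|^2$ and $\la Hu,u\ra+\frac\iota2\|u\|_{L^4}^4$.

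\begin{lmm}\label{lem:S}
Let $f$ be a radial Schwartz function with $\|f\|$ sufficiently small. Then:
\begin{enumerate}
\item[(i)] $\|S(f)-f+\frac{i\iota}2\cT(f)\|\le C\|f\|^5$;
\item[(ii)] for all $k\ge0$, $\|S^kf\|=\|f\|$ and $\la K_0S^kf,S^kf\ra\le\la K_0f,f\ra+C\|f\|^2\la Hf,f\ra$;
\item[(iii)] $S(D_\kappa f)=D_\kappa S(f)$ for all $\kappa>0$.
\end{enumerate}
\end{lmm}

\begin{proof}
On $[0,\pi/2]\times\R^2$ the Strichartz estimates give $\|u\|_{L^4}\le C\|f\|$ and $\|u-e^{-itH}f\|_{L^4}\le C\|f\|^3$. Replacing $u$ by $e^{-itH}f$ in Duhamel's formula therefore changes the nonlinear term by $O(\|f\|^5)$ in $L^{4/3}$, and so changes $u(\pi/2)$ by $O(\|f\|^5)$ in $L^2$. Since $e^{-i\pi H/2}=-1$ on radial functions, this proves (i).

The conservation laws and the inequality $\|u\|_{L^4}^4\le C\|u\|^2\la Hu,u\ra$ give $\la Hu(t),u(t)\ra\le(1+C\|f\|^2)\la Hf,f\ra$. As $H=4K_0+2$, this proves (ii). Part (iii) is verified in Appendix~\ref{app:lens}.
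\end{proof}

\section{Wave packets in the time of passage}\label{sec:packets}

\subsection{Definition of wave packets}
Throughout this section $N$ is a large integer, and constants do not depend on it. An error term $O(\cdot)$ with values in $\cH$ is measured in the $L^2$ norm.

\begin{defn}
A \emph{packet of size $b$} is a function $h=\Pi(\beta e^{iN\Phi})$, where $\beta$ and $\Phi-\theta$ are smooth functions on $\TT$, $\Phi$ is real, and
\[
\|\beta\|_{C^8}\le b,\qquad\|\Phi'-1\|_{C^8}\le\tfrac14.
\]
\end{defn}

With $N=x_{\mathrm{1c}}^{-2}$, the phase $N\Phi(\theta)$ has the form of the leading term $\varphi_0(t)/x_{\mathrm{1c}}^2$ in the phase functions of \cite{HJ}.

If $n\notin[N/2,2N]$, then $|N\Phi'-n|\ge c(N+|n|)$. Eight integrations by parts show that the $n$th Fourier coefficient of $\beta e^{iN\Phi}$ is then $O(b(N+|n|)^{-8})$. Let $h^\flat$ be the part of $h$ with frequencies in $[N/2,2N]$. We conclude that
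\begin{equation}\label{eq:flat}
\|h-h^\flat\|_{L^\infty(\TT)}+\|h-\beta e^{iN\Phi}\|_{L^\infty(\TT)}\le CbN^{-7},\qquad\|h^\flat\|_{L^\infty(\TT)}\le Cb.
\end{equation}

\subsection{Scattering of a packet by a Gaussian}
Set $F(\xi)=(\pi\xi)^{-1/2}$ and $\gamma=-F'(1)=1/(2\sqrt\pi)$.

\begin{lmm}\label{lem:WKB}
Let $h=\Pi(\beta e^{iN\Phi})$ be a packet of size $b$. Suppose that $|p|+\|\Phi'-1\|_{C^8}\le\eta$, with $\eta$ sufficiently small. Then $\pi_p^{-1}h$ is a packet of size $Cb$, and
\[
\Lambda_ph=\Pi\Big(e^{iN\Phi}\Big[N^{-1/2}F(\Phi'/\varphi_p')\beta-\gamma N^{-3/2}\big(\tfrac14\beta-i\beta'\big)\Big]\Big)+O\big(b\eta N^{-3/2}+bN^{-5/2}\big).
\]
\end{lmm}

\begin{proof}
We begin with $\Lambda$ acting on an arbitrary packet. Choose $\tilde F\in C_c^\infty(\R)$ equal to $F$ on $[1/3,3]$, and write $\tilde F(\xi)=\int\phi(\varsigma)e^{i\varsigma\xi}d\varsigma$ with $\phi$ Schwartz. By \eqref{eq:omega} and \eqref{eq:flat},
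\[
\Lambda h=N^{-1/2}\,\Pi\,\tilde F\big((D_\theta+\tfrac14)/N\big)(\beta e^{iN\Phi})+O(bN^{-5/2}).
\]
The operator $e^{i\varsigma D_\theta/N}$ is translation by $\varsigma/N$. Taylor's formula gives
\[
e^{i\varsigma/4N}(\beta e^{iN\Phi})(\theta+\varsigma/N)=e^{iN\Phi+i\varsigma\Phi'}\Big[\beta+\frac1N\Big(\frac{i\varsigma}4\beta+\varsigma\beta'+\frac{i\varsigma^2}2\Phi''\beta\Big)+O\big(b\la\varsigma\ra^5N^{-2}\big)\Big].
\]
Integrating against $\phi$, we obtain
\begin{equation}\label{eq:WKB0}
\Lambda h=\Pi\Big(e^{iN\Phi}\Big[N^{-1/2}F(\Phi')\beta+N^{-3/2}\Big(F'(\Phi')\big(\tfrac14\beta-i\beta'\big)-\tfrac i2F''(\Phi')\Phi''\beta\Big)\Big]\Big)+O(bN^{-5/2}).
\end{equation}

Now $\pi_p^{-1}h$ has amplitude $j_{-p}\cdot(\beta\circ\varphi_{-p})$ and phase $\tilde\Phi=\Phi\circ\varphi_{-p}$. Since $\|\tilde\Phi'-1\|_{C^8}\le C\eta$, it is a packet of size $Cb$. We apply \eqref{eq:WKB0} to it and then apply $\pi_p$. The leading term is as stated, because $\tilde\Phi'\circ\varphi_p=\Phi'/\varphi_p'$. In the term of order $N^{-3/2}$ we may replace $p$ by $0$, $\Phi'$ by $1$ and $\Phi''$ by $0$, at a cost of $O(b\eta N^{-3/2})$.
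\end{proof}

\subsection{Interaction of a packet with three other waves}
The next estimate requires nothing of the other three waves beyond square integrability. Put
\[
\nu=N^{-1/2}(\log N)^{1/2}.
\]

\begin{prop}\label{prop:trilinear}
If $h$ is a packet of size $b$, then for all $f_1,f_2,f_3\in\cH$,
\begin{align}
|\cQ(f_1,f_2,f_3,h)|&\le Cb\nu\,\|f_1\|\|f_2\|\|f_3\|,\label{eq:tri1}\\
|\cQ(\Lambda f_1,\Lambda f_2,f_3,h)|&\le Cb\nu N^{-1/2}\|f_1\|\|f_2\|\|f_3\|.\label{eq:tri2}
\end{align}
\end{prop}

\begin{proof}
By \eqref{eq:flat} we may replace $h$ by $h^\flat$. We first prove that
\begin{equation}\label{eq:bilinear}
\cQ(h^\flat,g,h^\flat,g)\le Cb^2\nu^2\|g\|^2\qquad\text{if }g_n=0\text{ for }n<N/4.
\end{equation}
The component of $h^\flat\otimes g$ in $V_k$ is $G_k(n)=h^\flat_ng_{k-n}$. Fix a Lipschitz function $0\le\zeta\le1$ that vanishes on $(-\infty,1/8]$ and equals $1$ on $[1/4,\infty)$. Let $\mathsf Z:V_k\to\ell^2(\Z)$ be multiplication by $\zeta(n/N)\zeta((k-n)/N)$, followed by extension by zero. Then $\mathsf Z^*G_k=G_k$.

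Let $\mathsf D$ be the operator on $\ell^2(\Z)$ with quadratic form $\sum|X(n)|^2+N^2\sum|X(n+1)-X(n)|^2$. The cutoff in $\mathsf Z$ has increments $O(1/N)$. Wherever it is nonzero at $n+1$, we have $(n+1)(k-n)\ge N^2/64$. So \eqref{eq:Casimir} gives
\[
\|\mathsf D^{1/2}\mathsf ZG\|\le C\|(1+\sC)^{1/2}G\|,
\]
uniformly in $k$. Interpolating with $\|\mathsf ZG\|\le\|G\|$ shows that $\mathsf D^{1/4}\mathsf Z(1+\sC)^{-1/4}$ is uniformly bounded. So is its adjoint. By Lemma~\ref{lem:spectrum} and Plancherel's theorem,
\[
\la\sQ G_k,G_k\ra\le C\|(1+\sC)^{-1/4}\mathsf Z^*G_k\|^2\le C\|\mathsf D^{-1/4}G_k\|^2\le C\int_{-\pi}^\pi\Big|\sum_nh^\flat_ng_{k-n}e^{in\vartheta}\Big|^2\frac{d\vartheta}{1+N|\vartheta|}.
\]
The inner sum is the $k$th Fourier coefficient of the product $h^\flat(\cdot+\vartheta)\,g$ on the circle. Summing over $k$, we get
\[
\cQ(h^\flat,g,h^\flat,g)\le C\|h^\flat\|_{L^\infty(\TT)}^2\|g\|^2\int_{-\pi}^\pi\frac{d\vartheta}{1+N|\vartheta|},
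\]
which proves \eqref{eq:bilinear}.

Let $f^{\mathrm{hi}}$ be the part of $f$ with frequencies at least $N/4$, and $f^{\mathrm{lo}}=f-f^{\mathrm{hi}}$. The relation $n_1+n_2=n_3+n_4\ge N/2$ implies
\[
\cQ(f_1,f_2,f_3,h^\flat)=\cQ(f_1^{\mathrm{hi}},f_2,f_3,h^\flat)+\cQ(f_1^{\mathrm{lo}},f_2^{\mathrm{hi}},f_3,h^\flat).
\]
In each term we apply the Cauchy--Schwarz inequality to \eqref{eq:Q}, pairing $h^\flat$ with the high frequency factor. That pair is bounded by \eqref{eq:bilinear}, and the other pair by $\sQ\le1/2$. Thus
\[
|\cQ(f_1,f_2,f_3,h^\flat)|\le Cb\nu\big(\|f_1^{\mathrm{hi}}\|\|f_2\|+\|f_1\|\|f_2^{\mathrm{hi}}\|\big)\|f_3\|.
\]
This gives \eqref{eq:tri1}. It also gives \eqref{eq:tri2}, since $\|\Lambda\|=1$ and $\|(\Lambda f)^{\mathrm{hi}}\|\le CN^{-1/2}\|f\|$.
\end{proof}

\section{Drift of the time of passage}\label{sec:drift}

\subsection{The initial data}
Let $\lambda$ be large, and let $N$ be an integer with $\lambda^{24}\le N\le e^\lambda$. Set
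\begin{equation}\label{eq:parameters}
\eta=\lambda^{-12},\qquad\mu=\eta N^{-1/2},\qquad b=\lambda^{10},\qquad T_*=\frac\pi\gamma N^{3/2}.
\end{equation}
Note that $\eta\ge N^{-1/2}$ and $\mu\ge N^{-1}$. In this section constants are independent of $\lambda$ and $N$, and $o(1)$ refers to the limit $\lambda\to\infty$.

Fix a real even function $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=2\pi$. Let $\alpha(\theta)=\lambda^{1/2}\chi(\lambda(\theta-\pi))$, extended periodically. Then $\|\alpha\|=1$ and $\|\alpha\|_{C^9}\le Cb$. Our initial datum is
\[
f_*=e_0+\mu h_*,\qquad h_*=\Pi(\alpha e^{iN\theta}).
\]
Its coefficients are real and rapidly decreasing, so $f_*$ is a real Schwartz function on $\R^2$. Since $\|K_0h_*\|\le N+C\lambda$, we have
\begin{equation}\label{eq:K0 initial}
\la K_0f_*,f_*\ra\le2\eta^2.
\end{equation}

\begin{lmm}\label{lem:initial}
For every $s>0$,
\[
\|\Delta^{s/2}f_*\|\le C_s\big(1+\mu N^{s/2}\lambda^{-s}\big),\qquad\||x|^sf_*\|\le C_s\big(1+\mu N^{s/2}\big).
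\]
\end{lmm}

\begin{proof}
By \eqref{eq:Delta}, $\Delta^kh_*=\Pi(e^{iN\theta}A^k\alpha)$, where $A=2(1+\cos\theta)(N+D_\theta)+1+e^{i\theta}$. In the variable $\lambda(\theta-\pi)\in[-1,1]$, the operator $\lambda^2N^{-1}A$ has coefficients that are uniformly bounded with all their derivatives, because $N\ge\lambda$. Hence $\|\Delta^kh_*\|\le C_k(N\lambda^{-2})^k$ for integers $k\ge0$. Similarly $\||x|^{2k}h_*\|\le C_kN^k$. H\"older's inequality gives the intermediate powers.
\end{proof}

Thus the packet initially has momentum of order at most $N^{1/2}/\lambda$. The main result of this section says that it reaches momentum $N^{1/2}$ at time $T_*$. We allow a small error in the equation, so that the result will apply to the iterates of $S$.

\begin{prop}\label{prop:drift}
Let $\lambda$ be sufficiently large. Suppose that $f:[0,T_*]\to\cH$ is continuous and piecewise $C^1$, that $f(0)=f_*$, and that
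\begin{equation}\label{eq:approx}
\|i\dot f-\iota\cT(f)\|\le N^{-8},\qquad\la K_0f,f\ra\le3\eta^2\qquad\text{on }[0,T_*].
\end{equation}
Then $\|1_{(N,\infty)}(\Delta)f(T_*)\|\ge\mu/2$.
\end{prop}

Complex conjugation of functions on $\R^2$ fixes $f_*$ and commutes with $\cT$, $K_0$ and $\Delta$. It therefore exchanges the two values of $\iota$. For the rest of this section we assume that $f$ is as in the proposition, with $\iota=1$.

\subsection{Modulation of the Gaussian}
Define $Re_n=(\frac12-\omega_n)^{-1}e_n$ for $n\ge2$, and $Re_0=Re_1=0$. Then $\|R\|=8$. Let $R_p=\pi_pR\pi_p^{-1}$.

\begin{lmm}\label{lem:modulation}
There are continuous, piecewise $C^1$ functions $p(t)$ and $a(t)$ such that
\[
f=\psi+r,\qquad\psi=a\pi_pe_0,\qquad r\perp\pi_pe_0,\ \pi_pe_1,
\]
and
\begin{equation}\label{eq:mod bounds}
|p|\le C\eta,\qquad\|r\|\le C\mu,\qquad\big||a|^2-1\big|+|\dot p|\le C\mu^2.
\end{equation}
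The function $\varrho=R_pr$ satisfies $\|\varrho\|\le C\mu$ and $(\frac12-\Lambda_p)\varrho=r$. Moreover,
\begin{equation}\label{eq:mod equations}
i\dot\psi=\tfrac12\psi+O(\mu^2),\qquad i\dot r=\Lambda_pr+O(\mu^2),\qquad i\dot\varrho=\Lambda_p\varrho+O(\mu^2).
\end{equation}
\end{lmm}

\begin{proof}
The derivatives of $\|f\|^2$ and $\cQ(f,f,f,f)$ are $2\operatorname{Re}\la\dot f,f\ra$ and $4\operatorname{Re}\la\dot f,\cT(f)\ra$. Both vanish if $i\dot f=\cT(f)$. By \eqref{eq:approx}, each quantity changes on $[0,T_*]$ by at most $CN^{-8}T_*\le\mu^2$. Since $|\la h_*,e_0\ra|\le CbN^{-7}$, we obtain $\|f\|^2=1+O(\mu^2)$.

The second condition in \eqref{eq:approx} gives $\|f-\la f,e_0\ra e_0\|\le2\eta$. Also $\pi_pe_1=e_1-pe_0+2\bar pe_2+O(|p|^2)$. By the implicit function theorem, the equation
\begin{equation}\label{eq:orth}
\la f,\pi_pe_1\ra=0
\end{equation}
has a unique small solution $p$, which depends smoothly on $f$ and satisfies $|p|\le C\eta$. Write $\pi_p^{-1}f=ae_0+w$ with $w\perp e_0,e_1$, and put $r=\pi_pw$. So far we know that $\|w\|\le C\eta$.

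To improve this, consider $\mathcal D(f)=\frac12\|f\|^4-\cQ(f,f,f,f)$, which is invariant under $\pi_p$. For $w\perp e_0$ and $|a|+\|w\|$ bounded, expansion gives
\begin{equation}\label{eq:deficit}
\mathcal D(ae_0+w)=|a|^2\la(1-2\Lambda)w,w\ra+O(\|w\|^3).
\end{equation}
In particular $\mathcal D(f_*)\le C\mu^2$, and hence $\mathcal D(f(t))\le C\mu^2$ on $[0,T_*]$. We have $1-2\omega_n\ge1/4$ for $n\ge2$, and $\|w\|$ is small. So \eqref{eq:deficit} gives $\|w\|\le C\mu$, and then $|a|^2=1+O(\mu^2)$.

Now \eqref{eq:T expand} and \eqref{eq:approx} imply
\begin{equation}\label{eq:f dot}
i\dot f=\tfrac12\psi+\Lambda_pr+O(\mu^2).
\end{equation}
Both explicit terms are orthogonal to $\pi_pe_1$. Differentiating \eqref{eq:orth} therefore gives $|\dot p|\le C|\la\dot f,\pi_pe_1\ra|\le C\mu^2$. Differentiating $a=\la f,\pi_pe_0\ra$ gives $i\dot a=\frac12a+O(\mu^2)$. This proves the first equation in \eqref{eq:mod equations}, and the second follows from \eqref{eq:f dot}.

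Finally, $(n+1)(\omega_n-\omega_{n+1})=\omega_n/2$, so the commutators $[K_\pm,R]$ are bounded. Also $[K_0,R]=0$. Hence $R_{p(t)}$ is piecewise strongly $C^1$, with derivative of norm at most $C|\dot p|$. Since $R_p$ commutes with $\Lambda_p$, the third equation follows from the second.
\end{proof}

\subsection{Construction of the test packet}
We next solve $i\dot h=\Lambda_{p(t)}h$ approximately, using the path $p(t)$ just found. It matters that the construction uses only the bound on $p$, and no bound on $\dot p$.

\begin{lmm}\label{lem:test}
There is a $C^1$ path $h:[0,T_*]\to\cH$ with $h(0)=h_*$ and $\|h\|\le1$, having the following properties.
\begin{enumerate}
\item[(i)] The functions $h$ and $N^{1/2}\dot h$, and their images under $\pi_{p(t)}^{-1}$, are packets of size $Cb$.
\item[(ii)] $\|i\dot h-\Lambda_{p(t)}h\|\le Cb\eta N^{-3/2}$.
\item[(iii)] $\|1_{[0,N]}(\Delta)h(T_*)\|\le C\lambda^{-2}$.
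\end{enumerate}
\end{lmm}

\begin{proof}
Let $\tau=N^{-3/2}t\in[0,\pi/\gamma]$. We solve the eikonal equation
\begin{equation}\label{eq:eikonal}
\partial_\tau\Phi+F(\Phi'/\varphi_p')=0,\qquad\Phi(0,\theta)=\theta.
\end{equation}
Its Hamiltonian $F(\xi/\varphi_p'(\theta))$ is continuous in $\tau$. It differs from $F(\xi)$ by $O(\eta)$ in every $C^k$ norm on $\TT\times[1/2,2]$, uniformly in $\tau$. The characteristic starting at $(\theta_0,1)$ is therefore $(\theta_0-\gamma\tau,1)+O(\eta)$, and this estimate can be differentiated any fixed number of times in $\theta_0$. So the characteristics do not cross for $\tau\le\pi/\gamma$. We obtain a solution $\Phi$ which is $C^1$ in $\tau$ and smooth in $\theta$, with $\Phi-\theta$ periodic and
\[
\|\Phi'-1\|_{C^8}\le C\eta,\qquad\|\partial_\tau\Phi\|_{C^8}\le C.
\]

Put $\beta(\tau,\theta)=e^{i\gamma\tau/4}\alpha(\theta+\gamma\tau)$, so that $i\partial_\tau\beta=-\gamma(\frac14\beta-i\beta')$. Let $h=\Pi(\beta e^{iN\Phi})$. Then
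\[
i\dot h=\Pi\Big(e^{iN\Phi}\big[-N^{-1/2}(\partial_\tau\Phi)\beta+iN^{-3/2}\partial_\tau\beta\big]\Big).
\]
This formula, \eqref{eq:eikonal} and Lemma~\ref{lem:WKB} give (i) and (ii).

At $t=T_*$ the amplitude $\beta$ is supported in $|\theta|\le1/\lambda$. On this set $2(1+\cos\theta)\Phi'=4+O(\lambda^{-2})$. Also $\|\beta\|=1$ and $\|\beta'\|\le C\lambda$. By \eqref{eq:Delta},
\[
\|(\Delta-4N)h(T_*)\|\le C(N\lambda^{-2}+\lambda)\le CN\lambda^{-2},
\]
and (iii) follows from the spectral theorem.
\end{proof}

\subsection{Testing the solution against the packet}

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
Let $m(t)=\la f(t),h(t)\ra$. By \eqref{eq:flat}, $m(0)=(1+o(1))\mu$. We shall show that $m$ is almost constant, with errors measured by
\[
\mathsf e=b\,\mu\,\eta\,N^{-3/2}(\log N)^{1/2}.
\]
From \eqref{eq:parameters} we have
\begin{equation}\label{eq:errors}
b\nu\mu^3\le\mathsf e,\qquad b\nu N^{-1/2}\mu^2=\mathsf e,\qquad bN^{-7}\le\mathsf e,\qquad\mathsf eT_*\le C\lambda^{-3/2}\mu.
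\end{equation}

We have $i\dot m=\la i\dot f,h\ra-\la f,i\dot h\ra$. In the first term we use \eqref{eq:approx} and \eqref{eq:T expand}. In the second we write $f=\psi+r$. By Lemma~\ref{lem:test}(i) and \eqref{eq:flat},
\begin{equation}\label{eq:psi h}
|\la\psi,h\ra|+|\la\psi,\dot h\ra|\le CbN^{-7}.
\end{equation}
The terms linear in $r$ combine to give
\[
(|a|^2-1)\la r,\Lambda_ph\ra+\la r,\Lambda_ph-i\dot h\ra=O\big(b\mu^3N^{-1/2}+b\mu\eta N^{-3/2}\big)=O(\mathsf e).
\]
The cubic term $\cQ(r,r,r,h)$ is $O(b\nu\mu^3)$ by \eqref{eq:tri1}. Therefore
\begin{equation}\label{eq:m dot}
i\dot m=2\cQ(\psi,r,r,h)+\cQ(r,r,\psi,h)+O(\mathsf e).
\end{equation}

The two remaining terms are too large to be estimated directly, but they oscillate in time. We remove them with the correctors
\[
m_1=\cQ(\psi,r,\varrho,h),\qquad m_2=\cQ(\varrho,\varrho,\psi,h).
\]
We differentiate these using \eqref{eq:mod equations}, recalling that $\cQ$ is conjugate linear in its last two arguments. By \eqref{eq:tri1}, the errors in \eqref{eq:mod equations} contribute $O(b\nu\mu^3)$, and the terms containing $\dot h$ contribute $O(b\nu N^{-1/2}\mu^2)$. Hence
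\begin{align*}
i\dot m_1&=\cQ\big(\psi,r,(\tfrac12-\Lambda_p)\varrho,h\big)+\cQ(\psi,\Lambda_pr,\varrho,h)+O(\mathsf e),\\
i\dot m_2&=2\cQ(\Lambda_p\varrho,\varrho,\psi,h)-\tfrac12\cQ(\varrho,\varrho,\psi,h)+O(\mathsf e).
\end{align*}
By \eqref{eq:invariance} and Lemma~\ref{lem:test}(i), the estimate \eqref{eq:tri2} holds for this $h$ with $\Lambda_p$ in place of $\Lambda$. Since $\Lambda_p\psi=\psi$, it shows that
\[
\cQ(\psi,\Lambda_pr,\varrho,h)=O(\mathsf e),\qquad\cQ(\Lambda_p\varrho,\Lambda_p\varrho,\psi,h)=O(\mathsf e).
\]
Using $r=(\frac12-\Lambda_p)\varrho$, we obtain
\begin{align*}
\cQ(\psi,r,r,h)&=i\dot m_1+O(\mathsf e),\\
\cQ(r,r,\psi,h)&=\tfrac14\cQ(\varrho,\varrho,\psi,h)-\cQ(\Lambda_p\varrho,\varrho,\psi,h)+O(\mathsf e)=-\tfrac i2\dot m_2+O(\mathsf e).
\end{align*}
So \eqref{eq:m dot} becomes
\[
\frac d{dt}\big(m-2m_1+\tfrac12m_2\big)=O(\mathsf e).
\]
We also have $|m_1|+|m_2|\le Cb\nu\mu^2\le C\mathsf eT_*$. Integrating and using \eqref{eq:errors}, we find that $m(T_*)=(1+o(1))\mu$.

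Let $P=1_{(N,\infty)}(\Delta)$. At time $T_*$, \eqref{eq:psi h} gives $|\la r,h\ra|=(1+o(1))\mu$. Lemma~\ref{lem:test}(iii) gives $|\la r,(1-P)h\ra|\le C\mu\lambda^{-2}$. Since $\|h\|\le1$, it follows that $\|Pr\|\ge(1-o(1))\mu$. Finally, $\|P\psi\|\le N^{-2}\|\Delta^2\psi\|\le CN^{-2}=o(1)\mu$. Thus $\|Pf(T_*)\|\ge\mu/2$ for large $\lambda$.
\end{proof}

\section{Growth of Sobolev norms}\label{sec:growth}

\subsection{Proof of the main theorem}
Constants may now depend on $s$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $\lambda$, let
\[
\sigma=\max\Big\{24,\frac{2(s+12)}{s-1}\Big\},\qquad N=\lceil\lambda^\sigma\rceil,\qquad B=\mu N^{s/2}=\lambda^{-12}N^{(s-1)/2}.
\]
Then $\lambda^{24}\le N\le e^\lambda$ and $B\ge\lambda^s$. This is where we need $s>1$. Let $J=\lceil N^{s+11}\rceil$, and define $\epsilon>0$ by $J\epsilon^2/2=T_*$. Then $\epsilon^2\le CN^{-s-9}$, and in particular $\epsilon B\le1$.

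Put $f^k=\epsilon^{-1}S^k(\epsilon f_*)$ for $0\le k\le J$. Let $f:[0,T_*]\to\cH$ be the piecewise linear path with $f(k\epsilon^2/2)=f^k$. By Lemma~\ref{lem:S}(i),
\[
\frac{f^{k+1}-f^k}{\epsilon^2/2}=-i\iota\cT(f^k)+O(\epsilon^2).
\]
On the $k$th interval $\|f-f^k\|\le C\epsilon^2$, so $\|i\dot f-\iota\cT(f)\|\le C\epsilon^2\le N^{-8}$. By Lemma~\ref{lem:S}(ii) and \eqref{eq:K0 initial},
\[
\la K_0f^k,f^k\ra\le2\eta^2+C\epsilon^2\le3\eta^2.
\]
By convexity the same bound holds along the whole path. Proposition~\ref{prop:drift} now gives
\begin{equation}\label{eq:final}
\|\Delta^{s/2}f^J\|\ge B/2.
\end{equation}

Choose $\kappa$ so that $\epsilon\kappa^sB=\lambda^{s/2}$, and let $u$ solve \eqref{eq:GP} with $u(0)=\epsilon D_\kappa f_*$. Lemma~\ref{lem:initial} and the inequalities $B\ge\lambda^s$, $\epsilon B\le1$ give
\begin{align*}
\|u(0)\|&\le C\epsilon\le C\lambda^{-s},\\
\|\Delta^{s/2}u(0)\|&\le C\epsilon\kappa^sB\lambda^{-s}=C\lambda^{-s/2},\\
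\||x|^su(0)\|&\le C\epsilon\kappa^{-s}B=C(\epsilon B)^2\lambda^{-s/2}\le C\lambda^{-s/2}.
\end{align*}
At time $T=J\pi/2$, Lemma~\ref{lem:S}(iii) shows that $u(T)=(-1)^J\epsilon D_\kappa f^J$. By \eqref{eq:final},
\[
\|\Delta^{s/2}u(T)\|\ge\tfrac12\epsilon\kappa^sB=\tfrac12\lambda^{s/2},\qquad T\le C\lambda^{\sigma(s+11)}.
\]
The theorem follows on taking $\lambda=(C_sM)^{2/s}$ with $C_s$ sufficiently large.
\end{proof}

\subsection{Proof of the corollaries}\label{subsec:corollaries}

\begin{proof}[Proof of Corollary~\ref{coro:CR}]
Equation \eqref{eq:CR} has a global flow on radial Schwartz functions, which conserves $\|g\|^2$ and $\la Hg,g\ra$; see \cite{FGH,GHT}. By \eqref{eq:K0 initial}, its solution $f$ with $f(0)=f_*$ satisfies \eqref{eq:approx} with $\iota=1$. Choose $\lambda,N,\epsilon,\kappa$ as in the preceding proof. By \eqref{eq:invariance}, the function $g(t)=\epsilon D_\kappa f(\epsilon^2t)$ also solves \eqref{eq:CR}, and $g(0)$ is real. The estimates above apply to $g$ at the times $0$ and $T=T_*/\epsilon^2=J/2$.
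\end{proof}

For the second corollary we use the modified wave operators of Hani and Thomann. We need only the following special case of their theorem. Their smallness hypothesis is stated in a weighted norm which is dominated by the norm used here, and the constant $c_0$ absorbs differences of sign and normalization.

\begin{thm}[Hani--Thomann \cite{HT}]\label{thm:HT}
Let $s$ be a sufficiently large integer. There are $\varepsilon>0$, an integer $k\ge0$ and a real number $c_0\ne0$ with the following property. Let $\hat G_0\in C^k(\R_\xi;\Sigma^s(\R^2))$ be supported in $0\le\xi\le1$ and have norm at most $\varepsilon$. For each $\xi$, let $\hat G(t,\xi)$ solve \eqref{eq:CR} with initial data $\hat G_0(\xi)$. Let $G(t)$ be the function on $\R^3$ whose Fourier transform in $x_3$ is $\hat G(t,\xi)$. Then \eqref{eq:cigar} has a solution $U\in C([0,\infty);\Sigma^s(\R^3))$ such that
\[
\big\|U(t)-e^{-it\tilde H}G(c_0\log t)\big\|_{\Sigma^s(\R^3)}\to0\qquad\text{as }t\to\infty.
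\]
\end{thm}

\begin{proof}[Proof of Corollary~\ref{coro:cigar}]
For $j\ge1$, choose a real smooth function $\chi_j$ supported in $I_j=[2^{-j},2^{1-j}]$, equal to $1$ on the middle third of $I_j$, and satisfying $\|\chi_j\|_{C^k}\le C2^{kj}$. Let $M_j=2^{(k+1)j}M_0$. Let $g_j$ and $T_j$ be the solution and the time constructed in Corollary~\ref{coro:CR} for $M=M_j$. Then $T_j\to\infty$ and $T_j\le M_j^{c(s)}$. The function
\[
\hat G_0(\xi)=\sum_{j\ge1}\chi_j(\xi)g_j(0)
\]
has norm at most $CM_0^{-1}$ in $C^k(\R;\Sigma^s)$. So Theorem~\ref{thm:HT} applies when $M_0$ is large.

On the middle third of $I_j$ we have $\hat G(t,\xi)=g_j(t)$. Since $g_j(0)$ is real, $g_j(-t)=\overline{g_j(t)}$. Hence, for either sign,
\[
\|G(\pm T_j)\|_{\Sigma^s(\R^3)}\ge C^{-1}2^{-j/2}M_j\ge C^{-1}M_j^{1/2}\ge C^{-1}T_j^{1/(2c(s))}.
\]
The group $e^{-it\tilde H}$ preserves this norm. Evaluating $U$ at the times $t_j=\exp(T_j/|c_0|)$ proves the corollary for any $\delta<1/(2c(s))$.
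\end{proof}

\appendix

\section{The spectrum of the resonant form}\label{app:spectrum}

\begin{proof}[Proof of Lemma~\ref{lem:spectrum}]
Suppose that $n_1+n_2+1=n_3+n_4$, and put $G=e_{n_1}\otimes e_{n_2}$, $G'=e_{n_3}\otimes e_{n_4}$. By \eqref{eq:Laguerre},
\[
\la\sQ\bK_+G,G'\ra-\la\sQ G,\bK_-G'\ra=\int_0^\infty(1+y\partial_y)(\ell_{n_1}\ell_{n_2}\ell_{n_3}\ell_{n_4})\,dy=0.
\]
So $\sQ$ commutes with $\bK_+$ and with its adjoint $\bK_-$.

For $G\in V_k$ we have $(\bK_-G)(n)=(n+1)G(n+1)+(k-n)G(n)$, and
\begin{multline*}
|(\bK_-G)(n)|^2+(n+1)(k-n)|G(n+1)-G(n)|^2\\
=(k+1)\big((n+1)|G(n+1)|^2+(k-n)|G(n)|^2\big).
\end{multline*}
Summing over $0\le n\le k-1$ gives $\sC=k(k+1)-\bK_+\bK_-$ on $V_k$. Since $[\bK_-,\bK_+]=2k+2$ on $V_k$, the operator $\bK_+$ is injective and commutes with $\sC$.

The kernel of $\bK_-$ in $V_j$ is spanned by $v_j(n)=(-1)^n\binom jn$. Hence $\sC v_j=j(j+1)v_j$, and $\sQ v_j=q_jv_j$ for some number $q_j$. The vectors $\bK_+^{k-j}v_j$, $0\le j\le k$, are nonzero and have the same eigenvalues as $v_j$. Their eigenvalues for $\sC$ are distinct, so they form an orthogonal basis of $V_k$.

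It remains to compute $q_j$. Let $W_j=\sum_nv_j(n)\ell_n\ell_{j-n}$, so that $\la\sQ v_j,v_j\ra=\int_0^\infty W_j^2\,dy$. By \eqref{eq:Laguerre}, the equation $\bK_-v_j=0$ implies $(j-y-y\partial_y)W_j=0$. Thus $W_j=c_jy^je^{-y}$, and comparison of leading coefficients gives
\[
c_j=\frac{(-1)^j}{j!}\sum_{n=0}^j(-1)^n\binom jn^2.
\]
The sum vanishes for odd $j$ and equals $\pm\binom j{j/2}$ for even $j$. Since $\|v_j\|^2=\binom{2j}j$, for even $j$ we obtain
\[
q_j=c_j^2\,\frac{(2j)!}{2^{2j+1}}\binom{2j}j^{-1}=\tfrac12\,4^{-j}\binom j{j/2}^2=\tfrac12\omega_{j/2}^2.
\]
By \eqref{eq:omega}, $q_j\le\min\{1/2,C/(j+1)\}$, which gives the stated bounds.
\end{proof}

\section{The lens transform}\label{app:lens}

Let $c\in\{0,1\}$, and let $v$ solve $i\partial_tv=(\Delta+c|x|^2)v+\iota|v|^2v$ on $\R^2$. Suppose that $\rho(t)>0$ satisfies $\ddot\rho+4\rho=4c\rho^{-3}$, and let $\tilde t(t)=\int_0^t\rho^{-2}$. Direct substitution shows that
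\begin{equation}\label{eq:lens}
u(t,x)=\rho^{-1}\exp\Big(\frac{i\dot\rho|x|^2}{4\rho}\Big)\,v\big(\tilde t(t),x/\rho\big)
\end{equation}
solves \eqref{eq:GP}. Indeed, the first order terms cancel, and the potential in the resulting equation for $v$ is $\rho^4\big(1+\ddot\rho/(4\rho)\big)|x|^2=c|x|^2$.

\begin{proof}[Proof of Lemma~\ref{lem:S}(iii)]
Take $c=1$ and $\rho^2=\kappa^{-2}\cos^22t+\kappa^2\sin^22t$. At $t=0$ and $t=\pi/2$ we have $\rho=\kappa^{-1}$, $\dot\rho=0$ and $\tilde t=t$. So \eqref{eq:lens} gives $u(0)=D_\kappa v(0)$ and $u(\pi/2)=D_\kappa v(\pi/2)$.
\end{proof}

Finally, take $c=0$ and $\rho=\cos2t$ on $|t|<\pi/4$, so that $\tilde t=\frac12\tan2t$ ranges over $\R$. In the normalization of \cite{GGH,HJ}, the asymptotic data $f_\pm$ of $v$ are defined by
\[
v(t,x)\sim(4\pi it)^{-1}e^{i|x|^2/4t}f_\pm(x/2t),\qquad t\to\pm\infty.
\]
Then \eqref{eq:lens} gives $u(\pm\pi/4,x)=\pm(2\pi i)^{-1}f_\pm(\pm x)$. For radial solutions, therefore, $S$ sends $\frac i{2\pi}f_-$ to $\frac i{2\pi}f_+$. This is the identification stated after \eqref{eq:S def}.

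\end{document}
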